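\documentclass[11pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Vortex filaments in three-manifolds]{Vortex filaments in three-manifolds:\\ quantization from stability}
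\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Circle-valued $p$-harmonic maps (as $p\uparrow2$) and solutions of the complex Ginzburg--Landau equation (as $\eps\downarrow0$) concentrate on stationary varifolds of codimension two. We study whether these varifolds are integral. For $p$-harmonic maps we prove that:
\begin{itemize}
\item on a closed 3-manifold, a bound on the Morse index forces the limit varifold to be integral;
\item without an index bound, every real density larger than $2$ occurs, in every dimension $n\ge3$.
\end{itemize}

For the Ginzburg--Landau equation, Pigati and Stern showed that the possible densities are $\{1\}\cup[2,\infty)$, and asked whether an index bound restricts them further. We show that it does in dimension three, where the densities then lie in $\{1,2,\dots,22\}\cup[23,\infty)$. We do not decide whether non-integer values above $23$ can occur.

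The proofs carry to codimension two the idea of Chan, Dipierro, Serra and Valdinoci that stability detects the lower-order interaction between collapsing sheets and keeps them apart.
\end{abstract}

\maketitle

\section{Introduction}

A standard way to look for minimal submanifolds is to obtain them as concentration sets of critical points of a better-behaved energy. In codimension two, this leads to maps into the circle, or close to it, and to their vortices. The limit is a stationary varifold, and the first question about it is the following:
\begin{quote}
Is the density of the limit varifold an integer?
\end{quote}
The answer matters most for critical points of bounded Morse index, since these are the ones that min-max methods produce.

\subsubsection*{The Ginzburg--Landau approach}
Concentration on a stationary rectifiable varifold was established by Lin and Rivi\`ere \cite{LR01} and by Bethuel, Brezis and Orlandi \cite{BBO}. Stern \cite{St21} constructed min-max solutions on closed manifolds. The density is an integer for minimizers \cite{LR99,ABO} and, in dimension two, for all solutions \cite{CM}. For recent results on minimizers of more general functionals, see \cite{CFW}.

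In dimension $n\ge3$, Pigati and Stern \cite{PS} proved that the set of possible densities is exactly $\{1\}\cup[2,\infty)$. Their non-integer examples are rescalings of the helical solutions of D\'avila, del Pino, Medina and Rodiac \cite{DDMR}. At the end of \cite[Section~1]{PS} they observe that these examples appear to be unstable. They ask whether stability or bounded index refines their theorem, and perhaps restores integrality.

\subsubsection*{The $p$-harmonic approach}
Stern \cite{St20} developed a scale-invariant alternative, based on stationary $p$-harmonic maps into $\bS^1$ with $p\uparrow2$. He proved concentration on a stationary rectifiable varifold of density at least one, and produced nontrivial families by min-max. He also proved that the density is an integer when $n=2$. Integrality for $n\ge3$ was left open. To our knowledge it has not been decided since, with or without an index bound.

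\subsubsection*{An idea from nonlocal minimal surfaces}
Chan, Dipierro, Serra and Valdinoci \cite{CDSV} studied stable $s$-minimal surfaces as $\sigma=1-s\downarrow0$; see \cite{DSTV} for the continuation of that work. The long-range interaction between two sheets is weaker than their surface tension by a factor $\sigma$. They show that it nevertheless survives in the stability inequality, where it prevents the sheets from coming closer than $\sigma^{1/2}$. Since $\sigma^\sigma\to1$, sheets separated by a power of $\sigma$ contribute independently to the leading-order energy.

Vortex filaments have the same balance between tension and interaction, with $\sigma=2-p$ or $\sigma=1/|\log\eps|$. We use this idea to study the integrality question.

\subsection{The two energies}
Let $(M,g)$ be a Riemannian manifold without boundary, and let $E(u)=\int_M e$. We consider two settings.
\begin{itemize}
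\item[(P)] $M$ is closed and oriented, $p\in[\frac32,2)$, $\sigma:=2-p$ and $e:=\frac1p|\nabla u|^p$. The map $u\in W^{1,p}(M,\bS^1)$ is \emph{stationary $p$-harmonic}. This means that it is critical for the variations $ue^{i\tau\varphi}$ and for composition with the flow $\phi^X_\tau$ of any vector field $X$.
\item[(GL)] $\eps>0$ is small, $\sigma:=1/|\log\eps|$ and $e:=\frac12|\nabla u|^2+W$, where $W:=(1-|u|^2)^2/(4\eps^2)$. The map $u:M\to\C$ solves $-\eps^2\Delta u=(1-|u|^2)u$.
\end{itemize}
In both settings we put $\mu:=\frac\sigma\pi\,e\,d{\rm V}_g$, so that a straight vortex of degree one has density one in the limit.

Let $u_k$ be a sequence of such maps with
\begin{equation}\label{bound}
\sigma_k\to0\qquad\text{and}\qquad\sup_k\mu_k(K)<\infty\quad\text{for all compact }K\subset M.
\end{equation}
By the main theorem of \cite{St20} in case (P), and by \cite[Theorem~1.1]{PS} in case (GL), a subsequence satisfies
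\begin{equation}\label{limit}
\mu_k\rightharpoonup\|V\|+f\,d{\rm V}_g ,
\end{equation}
where $f$ is smooth and $V$ is a stationary rectifiable varifold of codimension two.

The \emph{second inner variation} of $u$ is the quadratic form
\[
Q(X):=\frac{d^2}{d\tau^2}\Big|_{\tau=0}E\big(u\circ\phi^X_{-\tau}\big)
\]
on smooth compactly supported vector fields. We call $u$ \emph{stable} in an open set $\Omega$ if $Q(X)\ge0$ for all $X$ supported in $\Omega$. The \emph{index} of $u$ is the largest dimension of a space on which $Q$ is negative definite. In case (GL), $Q(X)$ is the usual second variation in the direction $X\cdot\nabla u$. Hence our index is at most the usual Morse index.

\subsection{Main results}
Our first result gives integrality for $p$-harmonic maps of bounded index on 3-manifolds.

\begin{theorem}\label{thmP}
Let $\dim M=3$, and let $u_k$ be stationary $p_k$-harmonic maps as in {\rm(P)} that satisfy \eqref{bound} and \eqref{limit}. Assume that their indices are bounded.

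Then $V$ is an integral varifold.
\end{theorem}

By \cite{AA}, it follows that $V$ is a finite stationary geodesic net with integer multiplicities. Our second result shows that the index bound cannot be dropped. It answers the unrestricted question negatively in all dimensions $n\ge3$.

\begin{theorem}\label{thmH}
Let $n\ge3$, let $\theta>2$ be a real number, and let $M=\bS^2\times\mathbb T^{n-2}$, where $\mathbb T=\R/2\pi\Z$. Let $\Gamma$ be the product of two antipodal points of $\bS^2$ with $\mathbb T^{n-2}$.

Then there are stationary $p$-harmonic maps $M\to\bS^1$ whose measures $\mu$ converge to $\theta\,\cH^{n-2}|_\Gamma$ as $p\uparrow2$.
\end{theorem}

Our third result concerns the question of Pigati and Stern.

\begin{theorem}\label{thmGL}
Let $\dim M=3$, and let $u_k$ be solutions as in {\rm(GL)} that satisfy \eqref{bound} and \eqref{limit}. Assume that their indices are bounded.

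Then, at $\|V\|$-almost every point, the density of $V$ belongs to
\[
\{1,2,\dots,22\}\cup[23,\infty).
\]
\end{theorem}

\begin{remark}
In dimension three, the index therefore tends to infinity along the examples of \cite{PS} with non-integer density below $23$. The same is true along the examples of Theorem~\ref{thmH} with any non-integer density.
\end{remark}

\begin{remark}
Nothing is assumed about the vortex set. The filaments may have any degrees and signs, and they may meet or reconnect.
\end{remark}

\subsection{Bundles of filaments and the logarithmic $N$-body system}
The following formal computation explains the proofs, but is not used in them. Consider $N$ nearly parallel filaments $t\mapsto(\sigma^{1/2}w_i(t),t)$ with degrees $d_i=\pm1$. Their energy is governed by the action
\begin{equation}\label{action}
\int\Big(\frac12\sum_i|w_i'|^2-\sum_{i\ne l}d_id_l\log|w_i-w_l|\Big)\,dt;
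\end{equation}
see \cite{dPK,CJ}. Its Euler--Lagrange system plays the role that the D\'avila--del Pino--Wei system has in \cite{CDSV}. Non-integer densities arise when a bounded orbit, such as a helix, is shrunk to a size exponentially small in $1/\sigma$.

In \cite{CDSV}, adjacent sheets attract each other, and the interaction has a definite sign in the stability inequality. The interaction in \eqref{action} is harmonic, so its Hessian has trace zero and a different test is needed. Let $D=\sum d_i$, and let $a=b'$ with $b$ compactly supported. At a critical point $w$, the second variation of \eqref{action} in the direction $aw-bw'$ is
\begin{equation}\label{hardy}
\int\big(|w|^2(a')^2-(D^2-N)\,a^2\big)\,dt .
\end{equation}
On a bounded orbit, $D^2-N$ is the average of $|w'|^2$. So a bundle that is much thinner than $\sigma^{1/2}$ times its length can be stable only if $D^2=N$. In that case the interactions cancel and the density is an integer.

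The variation $aw-bw'$ dilates the bundle by the same factor along and across its axis. It is induced by a vector field which is almost conformal near the bundle. This is why \eqref{hardy} has a counterpart for general solutions, whose individual filaments cannot be identified.

\subsection{What remains open}
Theorem~\ref{thmGL} falls short of full integrality. A conformal field also dilates the Ginzburg--Landau cores, which have a preferred size. We undo this with a second deformation at a much smaller scale. Since we use no information on the shape of the cores, we lose a factor $9/8$, and this produces the number $23$. Removing the loss seems to require a classification of stable cores. For recent work on the stability of Ginzburg--Landau solutions, see \cite{dPLMWY,Stable}. Whether bounded index implies integrality in dimension $n\ge4$ is open for both energies.

\section{Outline of the proofs and organization of the paper}

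The material is arranged as follows.
\begin{itemize}
\item Bundles of filaments, for both energies (Section~\ref{sec:bundles})
 \begin{itemize}
 \item Gradient estimate (Lemma~\ref{lem:grad})
 \item Energy on good slices (Lemmas~\ref{lem:slices}--\ref{lem:zoom})
 \item Variations of a thin bundle (Proposition~\ref{prop:var}) and proof of Theorem~\ref{thmP}
 \end{itemize}
\item The Ginzburg--Landau equation (Section~\ref{sec:GL})
 \begin{itemize}
 \item Density of a thin bundle (Proposition~\ref{prop:GL}) and proof of Theorem~\ref{thmGL}
 \end{itemize}
\item Helical maps and proof of Theorem~\ref{thmH} (Section~\ref{sec:helix})
\end{itemize}
An appendix recalls two standard computations.

\subsection{Main ideas in Section~\ref{sec:bundles}}
After a blow-up, the maps are stable and their energy concentrates on a line with density $\theta$.

\step{Step 1: Separated filaments.}
On most planes orthogonal to the line, the energy is $\pi\theta/\sigma$ to leading order. Suppose that on one of these planes the vortex set has diameter at least $\sigma^4$. A further blow-up then gives two or more lines whose densities add up to $\theta$, and we conclude by induction. Separation arguments of this type are familiar from \cite{HT}.

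\step{Step 2: Thin bundles.}
Otherwise, the vortex set is extremely thin on most planes. We build the field suggested by \eqref{hardy}, allowing $a$ to vary only on those planes. On the remaining planes the field is conformal near the axis, so no information about them is needed. In case (P), stability gives $\theta\ge D^2$ and stationarity gives $\theta\le D^2$, where $D$ is the total degree. Inner variations were used to pass stability to singular limits in \cite{Ser,Le}. Here the leading term cancels, and we compute the next one.

\subsection{Main ideas in Section~\ref{sec:GL}}
At scale $\eps^s$, the vortex set breaks into many short thin bundles. Let $F$ be the sum of their squared degrees on a slice. Then $\theta$ is the average of $F$ over $s\in(0,1)$. This is the energy identity of \cite{PS}, and we prove the version that we need. We then show that, on average, $\frac89D^2\le F\le D^2$. For the lower bound, we dilate the large bundle and contract the cross-sections of the small ones by three quarters of that amount. With this choice the potential energy drops out of the second variation.

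\section{Bundles of filaments}\label{sec:bundles}

In Sections~\ref{sec:bundles} and~\ref{sec:GL}, the sequence $u_k$ is as in Theorem~\ref{thmP} or Theorem~\ref{thmGL}. We usually omit the index $k$ and pass to subsequences without comment. The symbol $o(1)$ refers to $k\to\infty$.

\subsection{Notation and preliminaries}
In case (GL) we set $p:=2$. The \emph{vortex set} $S$ is the singular set of $u$ in case (P), and $\{|u|\le\frac12\}$ in case (GL). We write
\[
j:={\rm Im}(\bar u\nabla u),\qquad \Pi:=|\nabla u|^{p-2}\,\nabla u\otimes\nabla u,\qquad T:=eI-\Pi .
\]
Then $\dv(|\nabla u|^{p-2}j)=0$, and
\begin{equation}\label{trace}
2e-\tr\Pi=\sigma e\quad\text{in case (P)},\qquad 2e-\tr\Pi=2W\quad\text{in case (GL)}.
\end{equation}
Let $X$ be a compactly supported Lipschitz field. For the Euclidean metric, we have
\begin{equation}\label{variations}
\int T:DX=0\qquad\text{and}\qquad Q(X)=\int q(DX),
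\end{equation}
where
\begin{equation}\label{q}
q(A):=e\big((\tr A)^2-\tr A^2\big)-2(\tr A)\,\Pi:A+\Pi:(AA^T+2A^2)-(2-p)\frac{(\Pi:A)^2}{\tr\Pi}.
\end{equation}
For a metric $g$ close to the Euclidean metric $g_0$, the two identities hold with errors bounded by $C\|g-g_0\|_{C^2}\int e\,(|X|+|DX|)^i$, with $i=1$ and $i=2$ respectively. See Appendix~\ref{app}.

Call a point \emph{unstable} if each ball around it is unstable for all large $k$. Fields with disjoint supports are $Q$-orthogonal, so there are only finitely many unstable points. Fix any other point $x_\circ$. Along a subsequence, all the $u_k$ are stable in a small coordinate ball $\Omega$ around $x_\circ$. We choose the coordinates so that $g(x_\circ)=g_0$, and we set $d:=\dist(\cdot,S\cup\partial\Omega)$.

Fix a small $r_0\ge\diam\Omega$. In case (P), every $r\in(0,r_0]$ is called \emph{admissible}. In case (GL), we also require $r\ge\eps^s$ for some fixed $s<1$, and constants may depend on $s$.

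\begin{lemma}\label{lem:known}
Let $x\in\Omega$ and let $r$ be admissible.
\begin{itemize}
\item[(a)] We have $\mu(B_r(x))\le Cr^{3-p}$. If $x\in S$, then $\mu(B_r(x))\ge cr^{3-p}$. In case (GL), more precisely, $\int_{B_r(x)}e\ge\eta\,r\log(r/\eps)$ for $x\in S$, with $\eta>0$ independent of $s$.
\item[(b)] If $B_{2r}(x)\cap S=\varnothing$, then, for some $\alpha>0$,
\[
\|j\|_{L^\infty(B_r(x))}+r^\alpha[j]_{C^\alpha(B_r(x))}\le C\Big(\fint_{B_{2r}(x)}|j|^p\Big)^{1/p}.
\]
In case (GL), also $W+|\Pi-j\otimes j|\le C\eps^2\sigma^{-2}r^{-4}$ in $B_r(x)$.
\item[(c)] In case (GL), $|u|+\eps|\nabla u|\le C$ and $\int_{B_r(x)}(W+|\nabla|u||^2)\le Cr$.
\end{itemize}
\end{lemma}

These facts are known. The upper bound in (a) is the monotonicity formula. The lower bound is the density estimate at singular points of \cite{St20} in case (P). In case (GL) it is the clearing-out theorem of \cite{LR01,BBO}; see \cite{PS} for general metrics. In case (P), (b) is the $C^{1,\alpha}$ estimate for the $p$-harmonic phase \cite{DiB,Tol}, which is uniform for $p\in[\frac32,2]$. Its Ginzburg--Landau version is recalled in Appendix~\ref{app}. Part (c) is the rescaled form of the estimates of \cite{BOS} stated in \cite[Section~2.1]{PS}.

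We will often use that $\sigma^\sigma\to1$. By (a), (b) and a covering argument, for admissible $d$ and admissible $h\le r$,
\begin{equation}\label{crude}
|j|\le C\sigma^{-1/2}d^{-1},\qquad \big|\{\dist(\cdot,S)\le h\}\cap B_r(x)\big|\le Ch^pr^{3-p}.
\end{equation}

We also need the Jacobian estimate of Jerrard and Soner \cite{JS}. If $v\in H^1(B_1,\C)$ has Ginzburg--Landau energy at most $\Lambda|\log\eps|$ and $\eps$ is small, then
\begin{equation}\label{JS}
\Big|\int{\rm Im}(\bar v\nabla v)\cdot\curl\xi\Big|\le C(\Lambda)\|\xi\|_{C^1}\qquad\text{for all }\xi\in C^1_c(B_1,\R^3).
\end{equation}

\subsection{A gradient estimate}
Our first task is to remove the factor $\sigma^{-1/2}$ from \eqref{crude} near $S$.

\begin{lemma}\label{lem:grad}
At the points of $\Omega$ where $d$ is admissible, we have $|j|\le Cd^{-1}+C\sigma^{-1/2}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Take normal coordinates at $x\in\Omega$, and rescale an admissible ball $B_r(x)$ to $B_1$. We claim that the rescaled current satisfies
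\begin{equation}\label{divcurl}
\Big|\int j\cdot\curl\xi\Big|\le C\|\xi\|_{C^1},\qquad\Big|\int j\cdot\nabla\varphi\Big|\le C(1+r^2\sigma^{-1/2})\|\varphi\|_{C^1}
\end{equation}
for all $\xi$ and $\varphi$ supported in $B_1$.

In case (GL), the first inequality is \eqref{JS}. In case (P), put $\eps:=\exp(-1/\sigma)$ and $v:=u\min\{1,\dist(\cdot,S)/\eps\}$. By \eqref{crude}, we have $|v|^2|\nabla u|^\sigma\le C$, and the set $\{|v|<1\}$ has volume at most $C\eps^p\le C\eps^2$. Hence $v$ has Ginzburg--Landau energy at most $C/\sigma=C|\log\eps|$. By H\"older's inequality, its current is $o(1)$-close to $j$ in $L^1$. So \eqref{JS} gives the first inequality here too.

For the second inequality we use $\dv(|\nabla u|^{p-2}j)=0$. The metric is $g_0+O(r^2)$, and $\|j\|_{L^1}\le C\sigma^{-1/2}$. In case (P) we also have $\big||j|^{-\sigma}j-j\big|\le C\sigma(1+|j|^p)$, and the right-hand side has bounded integral. This proves \eqref{divcurl}.

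\step{Step 2.} Let $\zeta$ be a radial mollifier supported in $B_1$, and let $m_x(r):=\int\zeta_r\,j$ in normal coordinates at $x$. By Newton's theorem, $\zeta-\zeta_{1/2}=\Delta\Phi$ with $\Phi\in C^\infty_c(B_1)$. For a constant vector $v$, we have $v\,\Delta\Phi=\nabla\partial_v\Phi-\curl\curl(\Phi v)$. Thus \eqref{divcurl} gives
\[
|m_x(r)-m_x(r/2)|\le Cr^{-1}+Cr\sigma^{-1/2}.
\]
Summing over dyadic radii up to $r_0$, we obtain $|m_x(r)|\le Cr^{-1}+C\sigma^{-1/2}$.

\step{Step 3.} Let $h:=0$ in case (P). In case (GL), let $h:=\eps^{s'}$ with $s<s'<1$. Set
\[
w:=d^{-1}+\sigma^{-1/2}+\sigma^{-1/2}hd^{-2},\qquad K:=\sup_{\{d>h\}}|j|/w .
\]
By \eqref{crude}, $K$ is finite. Let $\lambda\in(0,\frac18)$. If $h<d(x)\le h/\lambda$, then \eqref{crude} gives $|j(x)|\le Cw(x)/\lambda$. If $d(x)>h/\lambda$, then Step~2 and Lemma~\ref{lem:known}(b) give
\[
|j(x)|\le|m_x(\lambda d(x))|+C\lambda^\alpha\sup_{B_{d(x)/2}(x)}|j|\le C(\lambda^{-1}+\lambda^\alpha K)\,w(x).
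\]
Choosing $\lambda$ small, we find $K\le C$. Where $d$ is admissible, the last term of $w$ is smaller than the first.
\end{proof}

Let $r\le\sigma$ be admissible, and let $x$ be close to $x_\circ$. For $\lambda\in(0,1)$, we deduce
\begin{equation}\label{L1}
\int_{B_r(x)}|j|\le Cr^2,\qquad\int_{B_r(x)\cap\{d\le\lambda r\}}|j|\le C\big(\lambda^{1/2}+o(1)\big)r^2 .
\end{equation}
Indeed, on $\{d\ge\sigma r\}$ we combine Lemma~\ref{lem:grad} with the volume bound in \eqref{crude}. On $\{d\le\sigma r\}$ we use H\"older's inequality.

\subsection{Blow-ups}
A \emph{blow-up} is a subsequence of maps $y\mapsto u_k(x_k+r_kL_ky)$. Here $x_k\to x_\circ$, the radii $r_k\to0$ are admissible, and the matrices $L_k$ converge to an orthogonal matrix. These maps are stable solutions for metrics that converge to $g_0$ in $C^2_{\rm loc}(\R^3)$. They have the same exponent $p$ in case (P), and the parameter $\eps_k/r_k$ in case (GL).

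From now on, $u,\eps,\sigma,\mu,j,S,d$ refer to the blow-up under discussion. A blow-up of a blow-up is again a blow-up, and the new $\sigma$ is comparable to the old one. Lemma~\ref{lem:known}, \eqref{crude} and \eqref{L1} hold on compact sets. Lemma~\ref{lem:grad} becomes
\begin{equation}\label{grad}
|j|\le Cd^{-1}+o(\sigma^{-1/2}),
\end{equation}
with $C$ independent of the compact set. We may assume that $\mu\rightharpoonup\mu_\infty$ and that $S$ converges locally in the Hausdorff sense. By Lemma~\ref{lem:known} and \eqref{grad}, the limit of $S$ is the support of $\mu_\infty$, and $\sigma e\to0$ locally uniformly outside it.

We write $x=(z,t)\in\R^2\times\R$, and we denote planar discs by $B_r'$. The vertical axis is $\ell$, and $\vartheta$ is the angle around it.

\begin{definition}
A \emph{bundle} of density $\theta>0$ is a blow-up with $\mu_\infty=\theta\cH^1|_\ell$. Its \emph{degree} $D_k$ is the winding number of $u_k$ on $\partial B_1'\times\{0\}$.
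\end{definition}

Since $V$ is rectifiable, a diagonal argument shows that, for $\|V\|$-almost every $x_\circ$, the density of $V$ at $x_\circ$ is the density of a bundle. So it suffices to study bundles.

\begin{lemma}\label{lem:tilt}
For a bundle, $\sigma\Pi_{33}\to0$ in $L^1_{\rm loc}$. Conversely, if a blow-up has this property, then $\mu_\infty$ is a finite sum of vertical lines. Their densities are at least a constant $\eta_\circ>0$ that is independent of the blow-up.
\end{lemma}

\begin{proof}
Take $X=\varphi(x)\,(z,0)$ in \eqref{variations}. For a bundle, we obtain $\sigma\int\varphi\,(T_{11}+T_{22})\to0$. By \eqref{trace}, $T_{11}+T_{22}\ge\Pi_{33}\ge0$, which proves the first claim.

Conversely, if $\sigma\Pi_{33}\to0$, then $\sigma\Pi_{3i}\to0$ by the Cauchy--Schwarz inequality. Taking $X=\varphi e_3$ gives $\partial_3\mu_\infty=0$. The two bounds in Lemma~\ref{lem:known}(a) complete the proof.
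\end{proof}

By another diagonal argument, each of these lines yields a bundle. This bundle has the density of the line, and its degree is the winding number around the line.

\subsection{Good slices}
Fix a bundle of density $\theta$. Choose $\delta_k\downarrow0$ with $\sigma\int_{B_1'\times(-3,3)}\Pi_{33}\le\delta_k^2$, and let
\[
G:=\Big\{t\in(-1,1):\ \sigma\int_{B_1'\times(t-r,t+r)}\Pi_{33}\le\delta_kr\ \text{ for all }r\le2\Big\}.
\]
By the maximal inequality, $|G|\to2$. We also fix a smallest scale:
\[
\varrho:=\sigma^5\quad\text{in case (P)},\qquad \varrho:=\eps^{s_1}\quad\text{in case (GL)}.
\]
Here $s_1\in(0,1)$ is arbitrary, and constants may depend on it. For $t\in G$, let
\[
Z(t):=\{z\in B_1':\ (z,t')\in S\text{ for some }t'\text{ with }|t'-t|\le\varrho\}.
\]

\begin{lemma}\label{lem:slices}
The following statements hold for large $k$, uniformly in $t\in G$.
\begin{itemize}
\item[(i)] Uniformly in Borel sets $J\subset(-2,2)$ and in $r\in(0,1]$,
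\[
\mu(B_1'\times J)=\theta|J|+o(1),\qquad\mu\big(B_1'\times(t-r,t+r)\big)=2r\,(\theta+o(1)).
\]
\item[(ii)] $Z(t)$ is nonempty, and every $(z,t')\in S\cap(B_1'\times[-2,2])$ satisfies $\dist(z,Z(t))\le\frac13|t'-t|$. Consequently,
\begin{equation}\label{cone}
d(z,t')\ge\tfrac13\big(\dist(z,Z(t))-|t'-t|\big)\qquad\text{for }z\in B_1',\ |t'-t|\le\tfrac12 .
\end{equation}
\item[(iii)] $Z(t)$ is covered by at most $C$ discs of radius $2\varrho$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a radial cutoff $\chi$ with $\chi=1$ on $B'_{1/2}$ and support in $B_1'$. Fix also $\varphi\in C_c^\infty(-2,2)$ with integral one. Test stationarity with $X=\chi(z)f(t)e_3$, where $f$ has compact support and $f'=\mathbf 1_J-|J|\varphi$. Since $|f|\le C|J|$, we obtain
\[
(1+o(1))\,\mu(B_1'\times J)=(\theta+o(1))|J|+\frac\sigma\pi\int_{B_1'\times J}\chi\,\Pi_{33}.
\]
This gives (i). Part (iii) follows from (i) and Lemma~\ref{lem:known}(a).

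For (ii), let $(z,t')$ be as stated, with $h:=|t'-t|>\varrho$. We claim that $S$ contains a point within distance $h/4$ of $(z,t)$. Iterating this claim proves (ii).

Suppose that the claim fails along a sequence. Since $S$ converges to $\ell$, we have $h\to0$. Blow up at $(z,t)$ with radius $h$. As $t\in G$ and $h\ge\varrho$, Lemma~\ref{lem:tilt} shows that the new vortex sets converge to a union of vertical lines. This union contains $e_3$ or $-e_3$, and hence the origin, which is a contradiction.
\end{proof}

We call a radius $h$ \emph{regular} for $t\in G$ if $\varrho\sigma^{-3}\le h\le\sigma^2$ and no two points of $Z(t)$ have distance in $(\sigma^2h,h/\sigma)$. Then $Z(t)$ splits into \emph{clusters} of diameter at most $\sigma^2h$, at mutual distance at least $h/\sigma$. The degree of a cluster is the winding number of $u(\cdot,t)$ on the circle of radius $h$ around one of its points. Let $F(t,h)$ be the sum of the squares of these degrees. We set $F(t,h):=0$ if $t\notin G$ or if $h$ is not regular for $t$.

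\begin{lemma}\label{lem:regular}
\begin{itemize}
\item[(i)] Let $h_k$ be regular for $t_k\in G$, and let $z_k\in Z(t_k)$. Along a subsequence, the blow-up at $(z_k,t_k)$ with radius $h_k$ is a bundle of constant degree $D$. Its current converges to $D\nabla\vartheta$ locally uniformly in $\R^3\setminus\ell$.
\item[(ii)] We have $F\le C$. For $t\in G$, the radii in $[\varrho,1]$ that are not regular have $\frac{dh}h$-measure at most $C|\log\sigma|$.
\item[(iii)] Uniformly for $t\in G$, $\varrho\le r\le\frac12$ and $|t'-t|\le r/2$,
\begin{equation}\label{outer}
\frac\sigma\pi\int_{\{z\in B_1':\ \dist(z,Z(t))\ge r\}}e(z,t')\,dz=\sigma\int_r^1F(t,h)\,\frac{dh}h+o(1).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Part (ii) follows from Lemma~\ref{lem:slices}(iii), since \eqref{grad} and \eqref{cone} bound the degree of each cluster.

In (i), the limit is a union of vertical lines by Lemma~\ref{lem:tilt}, and it contains $\ell$. By \eqref{cone} it contains no other line. By \eqref{grad} and Lemma~\ref{lem:known}(b), the currents converge locally uniformly off $\ell$ to a field $j_\infty$ with $|j_\infty|\le C/|z|$. This field is curl-free off $\ell$ and has circulation $2\pi D$. By \eqref{L1}, the convergence also holds in $L^1_{\rm loc}(\R^3)$, so $\dv j_\infty=0$ in $\R^3$. Hence $j_\infty-D\nabla\vartheta$ is the gradient of an entire harmonic function. It is bounded by $C/|z|$, so it vanishes by the mean value property.

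For (iii), let $f(h)$ be the integral of $e(\cdot,t')$ over $B_1'\cap\{h\le\dist(\cdot,Z(t))\le2h\}$. By \eqref{grad} and Lemma~\ref{lem:slices}, we have $f(h)\le C+o(\sigma^{-1})h^2$ for all $h\ge r$. For regular $h$, part (i) gives $f(h)=\pi F(t,h)\log2+o(1)$. This holds uniformly, because (i) applies to every sequence of choices. Now integrate against $\sigma\,dh/h$, and use (ii) and $\sigma|\log\varrho|\le1$.
\end{proof}

\begin{lemma}\label{lem:zoom}
Let $t_k\in G$ and $z_k\in Z(t_k)$. Let $r_k\to0$ satisfy
\[
r_k\ge\diam Z(t_k),\qquad r_k\ge\varrho/\sigma,\qquad\sigma|\log r_k|\to s .
\]
Then the blow-up at $(z_k,t_k)$ with radius $r_k$ converges to finitely many vertical lines, whose degrees add up to $D_k$. If $s=0$, their densities add up to $\theta$. If $s>0$, which happens only in case (GL), then $D_k=D$ along a subsequence, and the densities add up to
\begin{equation}\label{thetas}
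\theta_s:=\frac{\theta-sD^2}{1-s}.
\end{equation}
If $r_k=\diam Z(t_k)$, there are at least two lines.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tilt} and \eqref{cone}, the limit consists of the vertical lines through the limit points of $(Z(t_k)-z_k)/r_k$. This gives the last statement. It also gives the statement on degrees, since the slice $\{t=t_k\}$ has no vortices with $2r_k\le|z-z_k|\le2$.

Let $\theta'$ be the total density, and consider the slab $B_1'\times(t_k-r_k,t_k+r_k)$. By Lemma~\ref{lem:slices}(i), its $\mu$-measure divided by $2r_k$ tends to $\theta$. The part where $\dist(z,Z(t_k))<2r_k$ contributes $(1-s)\theta'$, where the factor comes from the change of normalization. By \eqref{outer}, the rest contributes $0$ if $s=0$. If $s>0$, it contributes $sD^2$, because $F(t_k,h)=D_k^2$ for $r_k\sigma^{-2}\le h\le\sigma^2$.
\end{proof}

\subsection{Thin bundles and their variations}
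Let $\cC:=B_1'\times(-1,1)$.

\begin{definition}
A bundle of constant degree $D$ is \emph{thin} if:
\begin{itemize}
\item[(T1)] $\|g-g_0\|_{C^2}=o(\sigma)$ on compact sets;
\item[(T2)] $j\to D\nabla\vartheta$ locally uniformly off $\ell$, and $|j|\le C/d$ in $\cC\cap\{d\ge\sigma^2\}$;
\item[(T3)] there are Borel sets $H\subset(-1,1)$ with $|H|\to2$, and Borel maps $c:H\to\R^2$ tending uniformly to $0$, such that
\[
|z-c(t)|\le C\big(d(z,t)+\sigma^2\big)\qquad\text{for }t\in H,\ z\in B_1'.
\]
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:thin}
In Lemma~\ref{lem:regular}(i), suppose that $h_k$ is regular for all $t\in(t_k-h_k,t_k+h_k)$ outside a set of measure $o(h_k)$. Then the new bundle is thin, for a suitable choice of $L_k\to I$. If the original bundle is thin, one can take $L_k=I$.
\end{lemma}

\begin{proof}
By the Gram--Schmidt process, choose $L_k$ so that it maps horizontal planes to horizontal planes and makes the new metric Euclidean at the origin. Since $h_k\le\sigma^2$, (T1) holds. This step is unnecessary if (T1) held already. Property (T2) follows from Lemma~\ref{lem:regular}(i) and \eqref{grad}.

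Let $H$ be the rescaled set of those $t$ for which $h_k$ is regular. For such $t$, Lemma~\ref{lem:slices}(ii) gives a point of $Z(t)$ within distance $h_k$ of $z_k$. Let $c(t)$ be its rescaled position. Then $c\to0$, because the new vortex set converges to $\ell$. Every other point of $Z(t)$ is within $\sigma^2h_k$ of the chosen one, or at least $h_k/\sigma$ away from it. So \eqref{cone} gives (T3).
\end{proof}

Fix a thin bundle. For $\lambda\in(0,\frac12)$ we have
\begin{equation}\label{moment}
\int_{B_\lambda'\times H}|z-c(t)|\,e\le C\lambda+o(1).
\end{equation}
Indeed, the region $|z-c(t)|\le2C\sigma^2$ contributes $O(\sigma)$, and outside it $e\le C|z-c(t)|^{-2}$.

We now define the test fields. Let $a_k$ be uniformly Lipschitz functions on $\R$ that vanish outside $(-1,1)$. Assume that $a_k'=0$ almost everywhere outside $H$, and that $a_k\to a$ in $W^{1,2}$. Put
\[
\gamma(t):=(c(t),t),\qquad v_k:=\int a_k'\,\gamma\,dt,\qquad R_0:={\rm diag}(1,1,0).
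\]
Let $R_k$ be matrices with $R_kv_k=0$ and $R_k\to R\in\{I,R_0\}$. With the cutoff $\chi$ used above, set
\begin{equation}\label{field}
X_k(x):=\chi(z)\,R_k\int_{-1}^{t}a_k'(\tau)\,\big(x-\gamma(\tau)\big)\,d\tau .
\end{equation}
These fields are uniformly Lipschitz. They vanish outside $\cC$, because $a_k(1)=0$ and $R_kv_k=0$.

\begin{proposition}\label{prop:var}
If $R=I$, then
\begin{equation}\label{varI}
Q(X_k)=\int_\cC a_k^2\,q(R_k)-\pi D^2\int a^2\,dt+o(1).
\end{equation}
If $R=R_0$, then
\begin{align}
\int_\cC a_k\,T:R_k&=\pi D^2\int a\,dt+o(1),\label{poho}\\
Q(X_k)&=\int_\cC a_k^2\,q(R_k)+\pi D^2\int a^2\,dt+o(1).\label{var0}
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal F(A)$ denote $q(A)$ or, when $R=R_0$, either $q(A)$ or $T:A$. By (T1), the errors in \eqref{variations} are $o(1)$. So it suffices to compute the limit of
\[
\int_\cC\big(\mathcal F(DX_k)-\mathcal F(a_kR_k)\big).
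\]

\step{Step 1: Near the axis.} For $|z|<\frac12$ we have
\begin{equation}\label{DX}
DX_k=a_kR_k+a_k'\,\big(R_k(z-c(t),0)\big)\otimes e_3 .
\end{equation}
Thus the integrand is bounded by $C\,\mathbf 1_H(t)\,|z-c(t)|\,e$. By \eqref{moment}, the region $|z|<\lambda$ contributes $O(\lambda)+o(1)$.

\step{Step 2: Away from the axis.} Write $r=|z|$. For $r\ge\lambda$, we have $e\to D^2/(2r^2)$ and $\Pi\to D^2r^{-2}e_\vartheta\otimes e_\vartheta$ uniformly. Also $DX_k\to DX$ in $L^2$, where
\[
X=r\alpha\,e_r+\beta\,e_3,\qquad\alpha=\chi(r)a(t),\qquad\beta=\chi(r)b(t).
\]
Here $b=0$ if $R=R_0$. If $R=I$, then $b'=a$ and $b$ vanishes outside $(-1,1)$.

The matrix $DX$ has the entry $\alpha$ in the direction $e_\vartheta$, and the block
\[
B=\begin{pmatrix}\alpha+r\alpha_r&r\alpha_t\\ \beta_r&\beta_t\end{pmatrix}
\]
in the directions $e_r,e_3$. Substituting in \eqref{q} with $p=2$, we get
\[
q(DX)=\frac{D^2}{r^2}\big(\det B-\alpha\tr B+\alpha^2\big)=\frac{D^2}{r}\,\chi\chi'\,\big(ab'-a'b-a^2\big).
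\]
This vanishes for $r<\frac12$, and its integral is $-\pi D^2\int(2ab'-a^2)\,dt$. The integral equals $-\pi D^2\int a^2$ if $R=I$, and $\pi D^2\int a^2$ if $R=R_0$.

When $R=R_0$, we also have $T:DX=D^2\chi'a/(2r)$, whose integral is $-\pi D^2\int a$. Finally, in all three cases the limit of $\mathcal F(a_kR_k)$ is identically zero for $r\ge\lambda$. Letting $\lambda\downarrow0$ completes the proof.
\end{proof}

We will use two choices of $a_k$ and $R_k$.

\step{The dilation.}
Divide $(-1,1)$ into five equal intervals $J_1,\dots,J_5$, and let $a_k'=\sum_i\lambda_{k,i}\mathbf 1_{J_i\cap H}$. The conditions $\int a_k'=0$ and $v_k=0$ are four homogeneous linear equations. So they have a solution with $\sum_i\lambda_{k,i}^2=1$. Along a subsequence, $a_k\to a\not\equiv0$. We take $R_k=I$, and note that
\begin{equation}\label{qI}
q(I)=\sigma(1+\sigma)e\quad\text{in case (P)},\qquad q(I)=6W\quad\text{in case (GL)}.
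\end{equation}

\step{The transversal field.}
Fix $\delta\in(0,\frac12)$. Let $H_-:=H\cap(-1,-1+\delta)$ and $H_+:=H\cap(1-\delta,1)$. As $a_k$ we take the function $\psi_k$ with
\[
\psi_k'=\mathbf 1_{H_-}/|H_-|-\mathbf 1_{H_+}/|H_+|.
\]
Then $0\le\psi_k\le1$ and $\int\psi_k\to2-\delta$. Moreover, $\nu_k:=-v_k/|v_k|\to e_3$. We take $R_k=I-\nu_k\otimes\nu_k$, and we denote the field \eqref{field} by $Y_k$. Identity \eqref{poho} reads
\begin{equation}\label{poho2}
\int_\cC\psi_k\,\big(2e-\tr\Pi+\Pi(\nu_k,\nu_k)\big)\to\pi D^2(2-\delta).
\end{equation}

\subsection{Completion of the proof of Theorem~\ref{thmP}}

\begin{proof}[Proof of Theorem~\ref{thmP}]
We first show that a thin bundle has $\theta=D^2$. Recall that $\sigma e\rightharpoonup\pi\theta\,\cH^1|_\ell$. For the dilation, stability together with \eqref{varI} and \eqref{qI} gives
\[
0\le\lim_{k\to\infty}Q(X_k)=\pi(\theta-D^2)\int a^2\,dt .
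\]
So $\theta\ge D^2$. On the other hand, $\Pi\ge0$, so \eqref{poho2} and \eqref{trace} give $\theta\le D^2$.

Now take any bundle, of density $\theta$. By induction, we may assume that all bundles of density at most $\theta-\eta_\circ$ have integer density.

Suppose first that $\diam Z(t_k)>\sigma^4$ for some $t_k\in G$, along a subsequence. Lemma~\ref{lem:zoom} then writes $\theta$ as a sum of at least two densities of bundles. Each of them is at least $\eta_\circ$. Hence each is at most $\theta-\eta_\circ$ and is an integer.

Otherwise, the radius $\sigma^2$ is regular for every $t\in G$. Since $|G|\to2$, Fubini's theorem gives $t_k\in G$ to which Lemma~\ref{lem:thin} applies with $h_k=\sigma^2$. The resulting thin bundle has density $\theta$ by Lemma~\ref{lem:zoom}. Therefore $\theta=D^2$.
\end{proof}

\section{The Ginzburg--Landau equation}\label{sec:GL}

Throughout this section we are in case (GL). The identity $\theta=D^2$ is replaced by the following bounds.

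\begin{proposition}\label{prop:GL}
A thin bundle satisfies $\frac89D^2\le\theta\le D^2$.
\end{proposition}

\subsection{The energy near the cores}
Fix a bundle and $s_1\in(0,1)$, and recall that $\varrho=\eps^{s_1}$. Let $r\downarrow0$ in Lemma~\ref{lem:slices}(i), and use \eqref{outer} with $r=\varrho$. Uniformly for $t\in G$, we obtain
\begin{equation}\label{identity}
\theta=\int_0^{s_1}F(t,\eps^s)\,ds+\frac\sigma\pi\int_{\{\dist(z,Z(t))<\varrho\}}e(z,t)\,dz+o(1).
\end{equation}

\begin{lemma}\label{lem:cores}
\begin{itemize}
\item[(i)] We have $\int_{\cC\cap\{d\ge\varrho\}}W\to0$. Moreover, for $J\subset(-1,1)$,
\[
\int_{B_1'\times J}W\le C\,|J+(-2\varrho,2\varrho)|+o(1).
\]
\item[(ii)] There is a constant $C_0$, independent of $s_1$, such that for all $\Lambda\ge1$,
\[
\theta\,(2-C_0/\Lambda)\le\int_0^{s_1}\!\!\int_{-1}^1F(t,\eps^s)\,dt\,ds+C_0\Lambda^2(1-s_1)+o(1).
\]
\end{itemize}
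\end{lemma}

\begin{proof}
By Lemma~\ref{lem:known}(b) and \eqref{crude}, the first integral in (i) is at most $C\eps^2\sigma^{-2}\varrho^{-2}$. For $x\in S$, Lemma~\ref{lem:known} gives $\int_{B_{2\varrho}(x)}W\le C\mu(B_{\varrho/2}(x))$. A covering argument and Lemma~\ref{lem:slices}(i) then prove (i).

For (ii), let $G_\Lambda$ be the set of $t\in G$ such that
\[
\int_{B_1'\times(t-h,t+h)}W\le\Lambda h\qquad\text{for all }h\le1.
\]
By Lemma~\ref{lem:known}(c) and the maximal inequality, $|G_\Lambda|\ge2-C_0/\Lambda-o(1)$. Put
\[
U:=\{(z,t):\ t\in G_\Lambda,\ \dist(z,Z(t))<\varrho\},\qquad \hat\jmath:=\frac{j}{\max\{|u|^2,1/4\}}.
\]
Since $|u|+\eps|\nabla u|\le C_0$, we have
\[
|\curl\hat\jmath|+|\hat\jmath-j|^2\le C_0W,\qquad e\le C_0\big(|\hat\jmath|^2+W+|\nabla|u||^2\big).
\]
In view of \eqref{identity} and Lemma~\ref{lem:known}(c), it suffices to show that
\[
\sigma\int_U|\hat\jmath|^2\le C_0\Lambda^2(1-s_1)+o(1).
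\]

Let $\Phi$ be the Newtonian potential of $\delta_0-\zeta_\varrho$, where $\delta_0$ is the Dirac mass. It is supported in $\overline{B_\varrho}$, and $|\nabla\Phi|\le C_0|x|^{-2}$. We decompose
\[
\hat\jmath=\zeta_\varrho*\hat\jmath-\nabla\dv(\Phi*\hat\jmath)+\curl(\Phi*\curl\hat\jmath).
\]

The first term is at most $C/\varrho$ by \eqref{L1}, and $|U|\le C\varrho^2$. So its $L^2(U)$ norm is bounded.

In the second term, we may subtract from $\hat\jmath$ the divergence-free field $\sqrt{\det g}\,g^{-1}j$. The difference has local $L^2$ norm $o(\sigma^{-1/2})$. Convolution with $D^2\Phi$ has a bounded symbol, so the second term also has norm $o(\sigma^{-1/2})$.

The third term is at most $C_0\sum_hf_h$, where $h=\varrho,\varrho/2,\varrho/4,\dots$ and $f_h(x):=h^{-2}\int_{B_h(x)}W$. On a slice $B_{1/2}'\times\{t\}$ with $t\in G_\Lambda$, we have
\[
\|f_h\|_{L^1}\le C_0\Lambda h,\qquad\|f_h\|_{L^\infty}\le C_0\min\{\Lambda/h,\,h/\eps^2\}.
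\]
Therefore, on this slice,
\[
\int\Big(\sum_hf_h\Big)^2\le2\sum_{h'\le h}\|f_{h'}\|_{L^1}\|f_h\|_{L^\infty}\le C_0\Lambda^2\Big(1+\log\frac\varrho\eps\Big).
\]
Since $\sigma\log(\varrho/\eps)=1-s_1$, this proves (ii).
\end{proof}

\subsection{More on the transversal field}

\begin{lemma}\label{lem:Y}
For a thin bundle, and for any unit vectors $n_k\to e_3$, we have
\begin{align}
\int_\cC\psi_k\big(2W+\Pi(n_k,n_k)\big)&\ge\pi D^2(2-\delta)+o(1),\label{Y1}\\
Q(Y_k)&\le4\pi D^2+o(1),\label{Y2}\\
\int W\dv Y_k&=2\int_\cC\psi_kW+o(1).\label{Y3}
\end{align}
\end{lemma}

\begin{proof}
Let $m_k:=2n_k/(n_k\cdot\nu_k)-\nu_k$, and define $R_kx:=x-(m_k\cdot x)\nu_k$. Then $R_k\nu_k=0$ and $R_k\to R_0$. Since $\Pi\ge0$,
\[
T:R_k=2W+\Pi(\nu_k,m_k)\le2W+\frac{\Pi(n_k,n_k)}{(n_k\cdot\nu_k)^2}.
\]
So \eqref{Y1} follows from \eqref{poho}.

For the projection $I-\nu_k\otimes\nu_k$, formula \eqref{q} gives $q=2W+\Pi(\nu_k,\nu_k)$. As $\psi_k^2\le\psi_k\le1$, \eqref{Y2} follows from \eqref{var0} and \eqref{poho2}.

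Finally, $W\to0$ locally uniformly off $\ell$. Together with \eqref{DX} and \eqref{moment}, this gives \eqref{Y3}.
\end{proof}

\subsection{A stability inequality at two scales}

\begin{proof}[Proof of Proposition~\ref{prop:GL}]
Let $X_k$ be the dilation of the given thin bundle, with $a_k\to a\not\equiv0$. Fix $s_1\in(0,1)$.

\step{Step 1: The small bundles.}
By Lemma~\ref{lem:regular}(ii) and Fubini's theorem, we may pass to a subsequence with the following property. For almost every $s\in(0,s_1)$, the radius $r:=\eps^s$ is regular for all $t\in(-1,1)$ outside a set of measure $o(1)$. Fix such an $s$.

By averaging over the translates of the grid $2r\Z$, we find disjoint intervals $J_i=(t_i-r,t_i+r)$ which fill $(-1,1)$ up to measure $o(1)$. We can choose them so that $r$ is regular for each $t_i$, and for all $t\in J_i$ outside a set of measure $o(r)$, uniformly in $i$.

Choose a point $z_{il}$ in each cluster of $Z(t_i)$, and let $D_{il}$ be the degree of that cluster. The cylinders
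\[
\cC_{il}:=B_r'(z_{il})\times J_i
\]
are disjoint, and there are at most $C/r$ of them. By Lemma~\ref{lem:thin}, any sequence of them gives a thin bundle after rescaling. Let $\psi_{il}$ and $Y_{il}$ be the corresponding functions and transversal fields, scaled back to $\cC_{il}$ with the same Lipschitz constant for the fields. Then Lemma~\ref{lem:Y} holds in each $\cC_{il}$, with $D^2$ replaced by $rD_{il}^2$ and with errors $o(r)$ that are uniform in $i$ and $l$.

By Lemma~\ref{lem:slices}(ii), the set $S\cap(B_1'\times J_i)$ lies inside the cylinders $\cC_{il}$, and $d\ge r/3$ on the rest of this slab. If $r$ is regular for $t\in J_i$, then each $\cC_{il}$ contains exactly one cluster of $Z(t)$, and its degree is $D_{il}$. Hence, for every bounded piecewise continuous function $\varphi$,
\begin{equation}\label{riemann}
\sum_{i,l}2r\,\varphi(t_i)D_{il}^2=\int_{-1}^1\varphi(t)F(t,r)\,dt+o(1).
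\end{equation}

\step{Step 2: The upper bound.}
Let $\nu_k$ be the direction in \eqref{poho2} for the large bundle. Apply \eqref{Y1} with $n_k=\nu_k$ in every $\cC_{il}$ with $J_i\subset(-1+\delta,1-\delta)$, and add up the results. Comparing with \eqref{poho2} and using \eqref{riemann}, we find
\[
\int_{-1+\delta}^{1-\delta}F(t,r)\,dt\le2D^2+o(1).
\]
Since $F$ is bounded, we can let $\delta\downarrow0$ and then integrate in $s$. Lemma~\ref{lem:cores}(ii) gives
\[
\theta(2-C_0/\Lambda)\le2D^2+C_0\Lambda^2(1-s_1).
\]
Letting $s_1\uparrow1$ and then $\Lambda\to\infty$, we obtain $\theta\le D^2$.

\step{Step 3: The lower bound.}
We test stability with the uniformly Lipschitz field
\[
\widehat X_k:=X_k-\frac34\sum_{i,l}a_k(t_i)\,Y_{il}.
\]
By \eqref{q} and \eqref{trace}, the symmetric bilinear form associated with $q$ satisfies
\[
q(I,A)=2W\tr A\qquad\text{for every matrix }A.
\]
In $\cC_{il}$ we have $d\le3r$. So (T3) and \eqref{DX} give $DX_k=a_k(t_i)I+O(\sigma^2)$ there. Since $\int_\cC e\le C/\sigma$, this error is negligible in the mixed terms. By \eqref{Y3}, the mixed terms in $Q(\widehat X_k)$ therefore add up to
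\[
-3\sum_{i,l}a_k(t_i)^2\int W\dv Y_{il}+o(1)=-6\sum_{i,l}a_k(t_i)^2\int_{\cC_{il}}\psi_{il}W+o(1).
\]
The fields $Y_{il}$ live in disjoint cylinders. Using \eqref{varI}, \eqref{qI}, \eqref{Y2} and \eqref{riemann}, we get
\begin{equation}\label{twoscale}
\begin{split}
0\le Q(\widehat X_k)&\le6\Big(\int_\cC a_k^2W-\sum_{i,l}a_k(t_i)^2\int_{\cC_{il}}\psi_{il}W\Big)\\
&\qquad-\pi D^2\int a^2\,dt+\frac{9\pi}8\int a(t)^2F(t,r)\,dt+o(1).
\end{split}
\end{equation}

We have $\psi_{il}=1$ where $|t-t_i|\le(1-\delta)r$. Let $J$ be the complement of these intervals in $(-1,1)$. It has measure at most $2\delta+o(1)$ and at most $C/r$ components, and $\varrho=o(r)$. By Lemma~\ref{lem:cores}(i), the expression in parentheses in \eqref{twoscale} is thus at most $C\delta+o(1)$, with $C$ independent of $\delta$. Letting $\delta\downarrow0$, we conclude that
\[
D^2\int a^2\,dt\le\frac98\liminf_{k\to\infty}\int a(t)^2F(t,\eps^s)\,dt\qquad\text{for almost every }s\in(0,s_1).
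\]
By \eqref{identity}, $\int_0^{s_1}F(t,\eps^s)\,ds\le\theta+o(1)$ uniformly in $t$. Fatou's lemma now gives $s_1D^2\le\frac98\theta$, and we let $s_1\uparrow1$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thmGL}}

\begin{proof}[Proof of Theorem~\ref{thmGL}]
We prove that if a bundle has density $\theta<23$, then $\theta$ is an integer with the same parity as $D_k$ for large $k$. It is enough to prove this along a subsequence of any given subsequence. By induction, we may assume that it is true for densities at most $\theta-\eta_\circ$.

Choose $s_1<1$ with $s_1(\lfloor\theta\rfloor+1)>\theta$, and put
\[
w_k:=\sup_{t\in G}\diam Z(t).
\]
If $w_k>\sigma^4$ along a subsequence, the claim follows from Lemma~\ref{lem:zoom} and the induction hypothesis, as in the proof of Theorem~\ref{thmP}.

Suppose instead that $w_k\le\sigma^4$, and let
\[
s_0:=\lim_{k\to\infty}\sigma\,\big|\log\max\{w_k,\varrho\}\big|\in[0,s_1].
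\]
If $s=0$ or $0<s<s_0$, then the radius $\sigma^2\eps^s$ is regular for all $t\in G$. By Lemmas~\ref{lem:zoom} and~\ref{lem:thin}, we obtain a thin bundle of degree $D=D_k$ whose density is the number $\theta_s$ in \eqref{thetas}. Proposition~\ref{prop:GL} and the continuity of $s\mapsto\theta_s$ give
\[
\theta\le D^2\qquad\text{and}\qquad\theta_{s_0}\ge\tfrac89D^2 .
\]

If $\theta=D^2$, we are done. Suppose that $\theta<D^2$. Then $\theta_s$ is decreasing in $s$, and $\theta_{s_1}<0$ by the choice of $s_1$. So $s_0<s_1$.

Choose $t_k\in G$ with $r_k:=\diam Z(t_k)\ge w_k/2$. Lemma~\ref{lem:zoom} gives at least two lines, with total density $\theta_{s_0}\le\theta$ and total degree $D$. By the induction hypothesis, $\theta_{s_0}$ is an integer with the parity of $D$. Since $\theta_{s_0}<D^2$, it follows that
\[
\tfrac89D^2\le\theta_{s_0}\le D^2-2 .
\]
Hence $D^2\ge18$, so $|D|\ge5$ and $\theta_{s_0}\ge200/9>22$. As $\theta_{s_0}$ is an integer, we get $\theta\ge\theta_{s_0}\ge23$, which is a contradiction.
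\end{proof}

\section{Helical $p$-harmonic maps}\label{sec:helix}

The use of very fine helices comes from \cite{DDMR,PS}. For the $p$-energy no gluing is needed, because such helices can be found by minimization in a symmetry class.

\begin{proof}[Proof of Theorem~\ref{thmH}]
A stationary $p$-harmonic map remains so when we add variables on which it does not depend. So we may take $n=3$. Choose an integer $D$ with $D<\theta<D^2$. Let $\phi\in[0,\pi]$ be the colatitude and $\vartheta$ the longitude on $\bS^2$.

\step{Step 1: Minimization.}
For a positive integer $m$, consider the maps
\[
u(\phi,\vartheta,t)=e^{iDmt}\,v(\phi,\vartheta-mt),
\]
where $v\in W^{1,p}(\bS^2,\bS^1)$ is even across the equator. For such maps,
\[
|\nabla u|^p=\mathcal E(v):=\big(|\nabla v|^2+m^2|\partial_\vartheta v-iDv|^2\big)^{p/2}.
\]
Let $b(m)$ be the minimum of $\frac\sigma{2\pi}\int_{\{\phi<\pi/2\}}\mathcal E(v)$. It is attained, by the direct method.

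A minimizer gives a stationary $p$-harmonic map $u$. Indeed, $j$ and $T$ are invariant under the compact group generated by the screw motions and the reflection. So the first variation along a field $X$, or along a phase $\varphi$, is unchanged when $X$ or $\varphi$ is averaged over this group. The averaged variations preserve the class, and hence the first variation vanishes.

\step{Step 2: The choice of $m$.}
Let $m_0:=\lceil\sigma^{-4}\rceil$. Take an $\bS^1$-valued map $v_0$ on the unit disc that equals $e^{iD\vartheta}$ near the boundary. We require it to be smooth except for $D$ standard degree-one vortices in $B_\delta'$. Insert rescaled copies of $v_0$ in the two polar caps of radius $1/m_0$, and use $e^{iD\vartheta}$ elsewhere. The energy outside the caps is $O(\log m_0)$. Therefore
\[
b(m_0)\le D(1+\delta^2)+o(1)<\theta
\]
if $\delta$ and $\sigma$ are small.

Next, for any $m$, consider a parallel with $\sin\phi\ge D/m$ on which $v$ is of class $W^{1,p}$. If $v$ has degree $D$ there, the average of $\mathcal E(v)$ on the parallel is at least $(D/\sin\phi)^p$. If not, then $\int|\partial_\vartheta v-iDv|\,d\vartheta\ge2\pi$, and the average is at least $m^p\ge(D/\sin\phi)^p$. Hence
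\[
\liminf_{m\to\infty}b(m)\ge\sigma D^p\int_0^{\pi/2}(\sin\phi)^{1-p}\,d\phi=D^2+o(1)>\theta .
\]

Finally, $b(m)\le b(m+1)\le(1+1/m)^p\,b(m)$. Let $m=m(p)$ be the first integer above $m_0$ with $b(m)\ge\theta$. Then $b(m)\to\theta$ as $p\uparrow2$.

\step{Step 3: Concentration.}
Let $v$ be a minimizer for this $m$. By averaging, there is $\phi_0\in[\sigma^2,\sigma]$ with
\[
\phi_0^2\int\mathcal E(v)(\phi_0,\vartheta)\,d\vartheta\le\frac C{\sigma|\log\sigma|}.
\]
Since $\phi_0^2m^p\ge\sigma^{-2}$, the degree on this parallel is $D$. Thus $v(\phi_0,\vartheta)=e^{i(D\vartheta+\beta(\vartheta))}$ with $\beta$ periodic.

We modify $v$ in the zone $\phi_0\le\phi\le\pi-\phi_0$, evenly across the equator. For $\phi_0\le\phi\le2\phi_0$ we interpolate linearly between $\beta$ and its mean, and beyond that we use the mean. Since $m\ge1/\phi_0$, the new energy in the zone is at most
\[
C|\log\phi_0|+C\phi_0^2m^p\int|\beta'|^p\,d\vartheta=o(1/\sigma).
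\]
By minimality, $v$ satisfies the same bound. So every limit of $\mu$ is supported on the two polar circles. It is invariant under the screw motions, and it gives each circle the mass $2\pi\theta$. Therefore it equals $\theta\cH^1|_\Gamma$.
\end{proof}

\appendix
\section{Inner variations and vortex-free regions}\label{app}

\subsubsection*{The formulas \eqref{variations} and \eqref{q}}
Since $u$ is stationary, the flow of $X$ may be replaced by $x\mapsto x+\tau X(x)$ in the definition of $Q$. With $A=DX$, a change of variables shows that the Euclidean energy of the deformed map is
\[
\int\Big(\frac1p\big|\nabla u\,(I+\tau A)^{-1}\big|^p+W\Big)\det(I+\tau A)\,dx,
\]
where $W:=0$ in case (P). Expanding to second order in $\tau$ gives \eqref{variations} and \eqref{q}. For a general metric, the integrand also depends smoothly on $g(x+\tau X(x))$, and this gives the stated errors. Stationarity and stability extend to Lipschitz fields by mollification and dominated convergence.

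\subsubsection*{Lemma~\ref{lem:known}(b) in case (GL)}
Rescale so that $r=1$. Then the energy in $B_2$ is at most $C|\log\eps|$, and $u=fe^{i\varphi}$ with $\frac12\le f\le C$. The equations are
\[
\dv(f^2\nabla\varphi)=0,\qquad-\Delta f+f|\nabla\varphi|^2=\eps^{-2}f(1-f^2).
\]
All the estimates below are interior estimates.

By the De Giorgi--Nash theorem and Caccioppoli's inequality, there is $\kappa>0$ with $h^{-1}\int_{B_h(y)}|\nabla\varphi|^2\le Ch^{2\kappa}|\log\eps|$. Testing the second equation with $1-f$ times the square of a cutoff, we get
\[
h^{-1}\int_{B_{h/2}(y)}e\le C\big(h^{2\kappa}+\eps^2h^{-3}\big)|\log\eps| .
\]
This is small for $h=|\log\eps|^{-1/\kappa}$, so the small-energy estimate of \cite{CS} gives $e\le Ch^{-2}$. Hence $|1-f|\le C\eps/h$ and $|\nabla f|\le C/h$, so $f$ is bounded in $C^{1/2}$. Schauder's estimate for the first equation now gives the bound on $j=f^2\nabla\varphi$.

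In particular, $|\nabla\varphi|^2\le C|\log\eps|$. The maximum principle for the second equation then gives $|1-f|\le C\eps^2|\log\eps|$. Thus $|\Delta f|\le C|\log\eps|$ and, by interpolation, $|\nabla f|\le C\eps|\log\eps|$. The bounds on $W$ and on $\Pi-j\otimes j$ follow.

\end{document}
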